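\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cP}{\mathcal P}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Mon}{\mathrm{Mon}}
\newcommand{\sign}{\mathrm{sign}\,}

\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{definition}[lemma]{Definition}

\begin{document}

\title{The $h$-principle for immersions is not $C^2$-dense}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In positive codimension, a smooth map of a cube is a $C^1$-limit of immersions
as soon as its differential is a uniform limit of fields of injective linear
maps. We prove that this condition does not suffice for $C^2$-approximation.
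For example, there is a quadratic map $\R^{10}\to\R^{19}$ with a single singular
point which is a $C^1$-limit of immersions but not a $C^2$-limit of immersions.

More generally, for $q\geq 19$ and $d\leq q$, the immersions of a
$d$-dimensional cube in $\R^q$ have the same closure in the $C^1$ and $C^2$
topologies if and only if $q\geq 2d$. The obstruction comes from the liftings of
a matrix of linear forms attached to two arrangements of lines in the real
projective plane.
\end{abstract}

\maketitle

\section*{Introduction}

Let $f$ be a smooth map from the cube $[-1,1]^d$ to $\R^q$. A basic problem of
differential topology is to decide whether the singular points of $f$ can be
removed by a small perturbation, that is, whether $f$ is a limit of immersions.
The answer depends on the topology in which the perturbation is measured.

In \cite{Wh} Whitney proved that for $q\geq 2d$ immersions are dense in the
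$C^\infty$ topology. For $q>d$, the theory of Smale \cite{Sm} and Hirsch
\cite{Hi} settles the problem in the $C^0$ topology. Approximation with control
of the first derivatives goes back to Gromov and Eliashberg \cite{GE}. For
$q>d$, convex integration shows that $f$ is a $C^1$-limit of immersions if and
only if
\begin{itemize}
\item[$(*)$] $df$ is a uniform limit of continuous fields of injective linear
maps.
\end{itemize}
In the language of Gromov \cite[Sections 1.2.2 and 2.4]{Gr}, the $h$-principle
for immersions is \emph{$C^1$-dense}.

Here we study the next case of this density problem: is the $h$-principle for
immersions $C^2$-dense when $q>d$? Being an immersion puts no condition on second
derivatives. Hence $(*)$ already implies that the $2$-jet of $f$ is a uniform
limit of formal solutions, and the question is whether every smooth $C^1$-limit
of immersions is also a $C^2$-limit of immersions. We know of no earlier proof or
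counterexample.

The simplest singularities do not distinguish the two topologies. The cross-cap
$(x,xy,y^2)$ violates $(*)$, while the much more degenerate map $(x^2,y^2,0)$ is
the $C^\infty$-limit of the immersions $(x^2+\varepsilon y,y^2,\varepsilon x)$.
Nevertheless, the answer is negative. The following statement combines Theorems
\ref{th:C1} and \ref{th:C2} with Corollary \ref{cor:range}.

\vskip 1mm
\noindent{\bf Theorem A.} {\em
\begin{itemize}
\item[(i)] For every $n\geq 10$ there is a $C^\infty$ map
$f:\R^n\to\R^{2n-1}$, immersive outside the origin, which is a limit of
immersions in $C^{1,\alpha}$ for every $\alpha<1$, but is not a $C^2$-limit of
immersions on any neighborhood of the origin. If $n\equiv 2\pmod 4$, then $f$ can
be chosen to be a polynomial map of degree two.
\item[(ii)] Let $q\geq 19$ and $d\leq q$. In $C^\infty([-1,1]^d,\R^q)$, the
$C^1$-closure and the $C^2$-closure of the set of immersions coincide if and only
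if $q\geq 2d$.
\end{itemize}}
\vskip 1mm

Our construction does not decide the cases with $q\leq 18$ and $q<2d$.

The obstruction is algebraic. After a rescaling, a $C^2$-small perturbation of a
quadratic map looks like the addition of a linear map. On the level of
differentials, a constant matrix is added to a matrix of linear forms.
Equivalently, the matrix is lifted to one more variable. Topology only asks for a
continuous extension, and the example lies in the gap between these two
requirements.

A gap of this kind, between nonsingular bilinear maps and their continuous
analogues, was found by Gitler and Lam \cite{GL} for an existence problem. The
related question of removing a zero of index zero of a vector field by a
differentiably small perturbation was studied by Simon and Titus \cite{ST}. Our
matrices are variants of those that resolve the logarithmic bundles of Dolgachev
and Kapranov \cite{DK}. No result of these three papers is needed below.

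The paper is organized as follows. Sections \ref{sec:setting} and
\ref{sec:background} introduce a matrix $M_0$ of linear forms, which drops rank
along finitely many lines, and recall the topological tools. In Section
\ref{sec:liftings} we show that these lines detect every non-trivial lifting of
$M_0$ (Proposition \ref{prop:rigid}). The degeneracy along each half-line can be
resolved in two ways, and in Section \ref{sec:signs} we choose among them so that
the topological obstruction vanishes (Proposition \ref{prop:sigma}). The map $f$
is constructed in Section \ref{sec:construction}, and its two properties are
proved in Sections \ref{sec:C1} and \ref{sec:C2}.

\section{Setting}\label{sec:setting}

Fix $n\geq 10$ and a set $I=I_1\sqcup I_2$ with
\[
|I_1|=\lfloor n/2\rfloor+1,\qquad |I_2|=\lceil n/2\rceil+1.
\]
Thus $|I|=n+2$. The two \emph{blocks} $I_1,I_2$ have at least $6$ elements each,
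and at least $7$ if $n\geq 12$. Put
\[
V=\R^3,\qquad H=\Hom(V,\R^I),\qquad
Z=\Bigl\{z\in\R^I:\ \sum_{i\in I_1}z_i=\sum_{i\in I_2}z_i=0\Bigr\}.
\]
Then $\dim Z=n$. We use Euclidean norms and the associated operator norms, and
$S$ denotes the unit sphere of $Z$. Cones are invariant under positive scalars
and do not contain the origin.

Let $\ell_i$, $i\in I$, be linear forms on $V$, any three of which are
independent. A further generality condition will be imposed in Proposition
\ref{prop:rigid}. Fix $a\in\R^I$ whose coordinates have sum $1$ on each block.
Define an injective linear map $M_0:Z\to H$ and an element $A\in H$ by
\[
M_0(z)u=\bigl(z_i\ell_i(u)\bigr)_{i\in I},\qquad
Au=\bigl(a_i\ell_i(u)\bigr)_{i\in I}.
\]

\begin{definition}
The \emph{base points} are the vectors $p=(e_i-e_j)/\sqrt2\in S$, where $i\neq j$
lie in the same block. They form a finite set $\cP=-\cP$. For such a $p$, let
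$v_p=v_{-p}\in V$ be a unit vector with $\ell_i(v_p)=\ell_j(v_p)=0$, and let
$I(p)$ be the block that does \emph{not} contain $i$ and $j$. For $[u]$ near
$[v_p]$ in $\PP(V)$, for $w\in\R^I$ and for $L\in H$, we set
\[
\lambda_{p,u}(w)=\sum_{k\in I(p)}\frac{w_k}{\ell_k(u)},\qquad
\omega_p(L)=\lambda_{p,v_p}(Lv_p).
\]
\end{definition}

Note that $\omega_{-p}=\omega_p$ and that $\lambda_{p,u}(Lu)$ depends on $u$ only
through $[u]$. We will often use the identities
\begin{equation}\label{eq:lambda}
\lambda_{p,u}\bigl(M_0(z)u\bigr)=0\quad(z\in Z),\qquad \lambda_{p,u}(Au)=1.
\end{equation}

\begin{lemma}\label{lemma:base}\
\begin{itemize}
\item[(i)] The solutions of $M_0(z)u=0$ in $S\times\PP(V)$ are the pairs
$(p,[v_p])$ with $p\in\cP$.
\item[(ii)] For $p\in\cP$, the map
$T_p(\xi,\eta)=M_0(\xi)v_p+M_0(p)\eta$ is an isomorphism from
$p^\perp\times v_p^\perp\subset Z\times V$ onto $\ker\lambda_{p,v_p}$.
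\item[(iii)] For each $p\in\cP$, let $O_p$ be a neighborhood of $(p,[v_p])$ in
$S\times\PP(V)$ on which $\lambda_{p,u}$ is defined. There is $\varepsilon>0$
with the following property. If $(M_0(z)+E)u=0$, where $z\in S$, $u\neq0$,
$E\in H$ and $|E|\leq\varepsilon$, then for some $p\in\cP$ we have
$(z,[u])\in O_p$ and $\lambda_{p,u}(Eu)=0$.
\end{itemize}
\end{lemma}

\begin{proof}
At most two of the forms $\ell_i$ vanish at a given $u\neq0$. So $M_0(z)u=0$
forces $z$ to have at most two non-zero coordinates, which gives (i).

For (ii), let $p=(e_i-e_j)/\sqrt2$. The image of $T_p$ lies in
$\ker\lambda_{p,v_p}$ by \eqref{eq:lambda} and because $M_0(p)\eta$ is supported
on $\{i,j\}$. Suppose $T_p(\xi,\eta)=0$. The coordinates $i$ and $j$ give
$\ell_i(\eta)=\ell_j(\eta)=0$, so $\eta=0$. The other coordinates show that $\xi$
is supported on $\{i,j\}$, so $\xi=0$. Both spaces have dimension $n+1$.

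For (iii), by (i) and compactness $|M_0(z)u|/|u|$ has a positive lower bound
outside $\bigcup O_p$. Take a smaller $\varepsilon$ and apply \eqref{eq:lambda}.
\end{proof}

\section{Background: Stiefel manifolds and the $h$-principle}
\label{sec:background}

Let $\Mon\subset H$ be the open set of injective maps and $\Sigma\subset H$ the
submanifold of maps of rank two, which has codimension $n$. If $L\in\Sigma$ has
kernel $\R v$, then $\dot L\mapsto \dot Lv$ identifies the normal space of
$\Sigma$ at $L$ with $\R^I/L(V)$. The maps of smaller rank have codimension
greater than $n$.

The space $\Mon$ retracts onto the Stiefel manifold of $3$-frames in $\R^{n+2}$.
It is $(n-2)$-connected, and
\[
\pi_{n-1}(\Mon)=\mathbb Z\ \text{ for $n$ odd},\qquad
\pi_{n-1}(\Mon)=\mathbb Z/2\ \text{ for $n$ even}
\]
(see \cite[Section 25]{St}). A generator is obtained by fixing two vectors of the
frame and letting the third run through the orthogonal unit sphere. This has two
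consequences.

First, a small sphere linking $\Sigma$ is a generator. So a homotopy of maps
$S\to H$ which leaves $\Mon$ at a single point, and is transverse to $\Sigma$
there, changes the class in $\pi_{n-1}(\Mon)$ by $\pm1$. Second, an orthogonal
transformation of $\R^I$ acts on $\pi_{n-1}(\Mon)$ by its determinant, as one sees
from a reflection fixing the first two vectors.

Now let $\varphi:V\to Z$ be an injective linear map. For a map $g:Z\to\R^I$,
write $Dg(z)=dg_z\circ\varphi\in H$.

\begin{theorem}[Smale--Hirsch, Gromov]\label{th:h}
Let $g:Z\setminus\{0\}\to\R^I$ be a smooth map such that $Dg$ takes values in
$\Mon$ and $Dg|_S$ is null-homotopic in $\Mon$. Then there is a smooth map
$\hat g:Z\to\R^I$, equal to $g$ for $|z|\geq1$, such that $D\hat g$ takes values
in $\Mon$.
\end{theorem}

This is the relative Smale--Hirsch theorem for families of immersions of $\R^3$
in $\R^{n+2}$. It is also a case of the relative $h$-principle for open ample
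relations (\cite[Section 2.4]{Gr}, \cite[Chapter 18]{EM}). Indeed, a principal
slice of the relation ``$Dg$ is injective'' is empty, or is the whole of
$\R^{n+2}$, or is the complement of an affine plane.

\section{Liftings of the matrix $M_0$}\label{sec:liftings}

\begin{definition}
A \emph{lifting} of $M_0$ is a linear map $\R\times Z\to H$ that restricts to
$M_0$ on $\{0\}\times Z$. It has the form $(s,z)\mapsto M_0(z)+sL$ with $L\in H$.
It is \emph{trivial} if $L\in M_0(Z)$.
\end{definition}

By \eqref{eq:lambda}, a trivial lifting has $\omega_p(L)=0$ for all $p$. For
general lines the converse holds.

\begin{proposition}\label{prop:rigid}
For a general choice of the forms $\ell_i$, every $L\in H$ with $\omega_p(L)=0$
for all $p\in\cP$ belongs to $M_0(Z)$. If $n\geq12$, this remains true when any
one pair $\{p,-p\}$ is omitted from $\cP$.
\end{proposition}

\begin{proof}
Choose one block, label its forms $\ell_i$ by $i\in\mathbb Z/N$, and call the
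forms of the other block $m_1,\dots,m_{N'}$. Then $N\geq6$ and $N'\leq N+1$. Let
$v_{ij}=\ell_i\times\ell_j$ represent the node of the lines $\ell_i$ and
$\ell_j$. Let $L_1,\dots,L_{N'}\in V^*$ be the rows of $L$ in the other block.
After clearing denominators, the conditions $\omega_p(L)=0$ coming from the
chosen block say that the form
\[
G=\sum_{k=1}^{N'}L_k\prod_{h\neq k}m_h
\]
vanishes at all the nodes $v_{ij}$.

Consider the $N+1$ pairs of nodes
\[
(v_{i,i+1},\,v_{i+2,i+4})\quad(i\in\mathbb Z/N),\qquad (v_{1,4},\,v_{2,5}).
\]
Select $N'$ of these pairs, together with the node $v_{3,6}$. The selected nodes
are $2N'+1$ distinct points, and the four indices occurring in each pair are
distinct. We claim that, for general forms, the vanishing of $G$ at the selected
nodes implies
\begin{equation}\label{eq:trivial}
L_k=z_km_k\ \text{ for some } z_k\in\R \text{ with }\ \sum_k z_k=0.
\end{equation}
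The tuples \eqref{eq:trivial} give $G=0$ and form a subspace of codimension
$2N'+1$. So the claim asserts that the $2N'+1$ linear conditions are independent.
This is a Zariski open condition on $(\ell,m)$, and it is enough to verify it for
one choice, not necessarily in general position.

Take the $\ell_i$ general, and let $m_k$ define the line through the $k$-th
selected pair. This line contains no other node. Indeed, if it contained a
further node sharing an index with the pair, it would be one of the lines
$\ell_i$, and three of these lines would be concurrent. A node sharing no index
with the pair avoids it by generality.

Evaluating $G$ at the $k$-th pair now shows that $L_k$ vanishes at two points of
the line $m_k=0$. Hence $L_k=z_km_k$ for every $k$, and
$G=(\sum z_k)\prod m_h$. Evaluating at $v_{3,6}$ gives $\sum z_k=0$. This proves
the claim.

If $N\geq7$, the node $v_{0,3}$ has not been used. After relabeling, any
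prescribed node can play its role. We conclude by intersecting the finitely many
non-empty Zariski open sets obtained from the two blocks and all their labelings.
\end{proof}

From now on, the forms $\ell_i$ are fixed and satisfy Proposition
\ref{prop:rigid}.

\section{Sign patterns}\label{sec:signs}

A \emph{sign pattern} is a function $\sigma:\cP\to\{\pm1\}$. It is \emph{odd at
$p$} if $\sigma(-p)=-\sigma(p)$, and \emph{odd} if this holds for all $p$. A
continuous map $E:S\to H$ has \emph{type $\sigma$} if
$\sigma(p)\,\omega_p(E(p))>0$ for every $p\in\cP$.

Let $E$ have type $\sigma$. Apply Lemma \ref{lemma:base}(iii) to neighborhoods
$O_p$ on which $\sigma(p)\lambda_{p,u}(E(z)u)>0$. We find that $M_0+tE$ maps $S$
into $\Mon$ for all small $t>0$. The argument applies uniformly to the segment
joining two maps of type $\sigma$. Hence the class
\[
o(\sigma)=[M_0+tE]\in\pi_{n-1}(\Mon),\qquad 0<t\ll1,
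\]
depends only on $\sigma$.

\begin{lemma}\label{lemma:o}\
\begin{itemize}
\item[(i)] If $\sigma$ and $\sigma'$ differ at exactly one point, then
$o(\sigma')=o(\sigma)\pm1$.
\item[(ii)] If $\sigma$ is odd, then $o(-\sigma)=-o(\sigma)$.
\item[(iii)] If $\psi$ is a linear form on $Z$ with no zero in $\cP$, then
$o(\sign\psi)\equiv\binom{n+2}{2}\pmod2$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $p$ be the point where the patterns differ. Choose smooth functions
$\chi_{p'}$ on $S$, $p'\in\cP$, with disjoint supports and with $\chi_{p'}=1$ near
$p'$. For $s\in[-1,1]$ put
\[
E_s=\Bigl(s\chi_p+\sum_{p'\neq p}\sigma(p')\chi_{p'}\Bigr)A.
\]
The maps $E_{\pm1}$ have the two given types. For small $t>0$, Lemma
\ref{lemma:base} and \eqref{eq:lambda} show that $M_0(z)+tE_s(z)$ fails to be
injective only at $(z,s)=(p,0)$. The normal derivative at this point is
\[
(\xi,\dot s)\longmapsto M_0(\xi)v_p+t\dot s\,Av_p\mod M_0(p)V.
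\]
It is surjective by Lemma \ref{lemma:base}(ii), since $\lambda_{p,v_p}(Av_p)=1$.
So the homotopy crosses $\Sigma$ once and transversally.

(ii) Let $J$ change the sign of the coordinates in $I_1$. Its determinant is
$(-1)^{|I_1|}$ on $\R^I$ and $(-1)^{|I_1|-1}$ on $Z$, and $JM_0(Jz)=M_0(z)$. Let
$E$ have type $\sigma$ and put $E'(z)=JE(Jz)$. If $I(p)=I_2$, then
$\omega_p(E'(p))=\omega_{-p}(E(-p))$. If $I(p)=I_1$, then
$\omega_p(E'(p))=-\omega_p(E(p))$. Hence $E'$ has type $-\sigma$. Since
$(M_0+tE')(z)=J(M_0+tE)(Jz)$, the two classes differ by the product of the two
determinants, which is $-1$.

(iii) This is the classical argument of Stiefel and Hopf \cite{Ho}. For small
$t>0$, the linear map $M(z)=M_0(z)+t\psi(z)A$ sends $Z\setminus\{0\}$ to $\Mon$
and represents $o(\sign\psi)$. For general $L\in H$, the map $M+L$ leaves $\Mon$
at finitely many points, where it is transverse to $\Sigma$. Their number is
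congruent to $o(\sign\psi)$ modulo $2$.

These points correspond to the zeros of the section
$([s:z],[u])\mapsto M(z)u+sLu$ of $\mathcal O(1,1)^{\oplus(n+2)}$ on
$\R\PP^n\times\R\PP^2$, and these zeros are non-degenerate. Their number modulo
$2$ is the top Stiefel--Whitney number of the bundle. It is the coefficient of
$x^ny^2$ in $(x+y)^{n+2}$.
\end{proof}

\begin{proposition}\label{prop:sigma}
There is a sign pattern $\sigma$ with $o(\sigma)=0$ such that
\begin{equation}\label{eq:detect}
\{L\in H:\ \omega_p(L)=0\text{ whenever $\sigma$ is odd at $p$}\}=M_0(Z).
\end{equation}
If $n\equiv2\pmod4$, one can take $\sigma=\sign\psi$ for any linear form $\psi$
with no zero in $\cP$.
\end{proposition}

\begin{proof}
Start from $\sigma_0=\sign\psi$ and change its values one at a time, treating $p$
and $-p$ consecutively. We obtain patterns
$\sigma_0,\sigma_1,\dots,\sigma_{|\cP|}=-\sigma_0$. Those of even index are odd,
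and the others are odd outside one pair $\{p,-p\}$. By Lemma \ref{lemma:o},
\[
o(\sigma_{k+1})=o(\sigma_k)\pm1,\qquad
o(\sigma_k)\equiv\binom{n+2}{2}+k\pmod 2.
\]
If $n$ is even, one of $o(\sigma_0)$, $o(\sigma_1)$ vanishes, and it is the first
when $n\equiv 2\pmod 4$. If $n$ is odd, the integers $o(\sigma_k)$ go from
$o(\sigma_0)$ to $-o(\sigma_0)$ in unit steps, so one of them vanishes.

Let $\sigma=\sigma_k$ with $o(\sigma_k)=0$. For $n=10,11$ the binomial coefficient
is even, so $k$ is even and $\sigma$ is odd. Thus Proposition \ref{prop:rigid}
gives \eqref{eq:detect} in all cases.
\end{proof}

\section{Construction of the map $f$}\label{sec:construction}

We first realize $M_0$ as a derivative. Since any three of the forms are a basis
of $V^*$, there are non-zero numbers $c_i$, $i\in I$, such that
$\sum c_i\ell_i=0$ on each block. Define
\[
\varphi:V\to Z,\qquad \varphi(v)=\bigl(c_i\ell_i(v)\bigr)_{i\in I}.
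\]
For $v\neq0$, the vector $\varphi(v)$ has at least $n$ non-zero coordinates. So
$\varphi$ is injective and $\varphi(V)\cap\cP=\emptyset$.

Choose a complement $Z'$ of $\varphi(V)$ in $Z$, and write
$z=z'+\varphi(\pi z)$ with $z'\in Z'$ and $\pi z\in V$. The expression
$M_0(\varphi(v))u=(c_i\ell_i(v)\ell_i(u))_i$ is symmetric in $u$ and $v$.
Therefore the quadratic map
\[
g_0(z)=M_0(z')\,\pi z+\tfrac12M_0(\varphi(\pi z))\,\pi z
\]
satisfies $Dg_0=M_0$. For any smooth $g:Z\to\R^I$, consider
\[
f_g:Z\to Z'\times\R^I\cong\R^{2n-1},\qquad f_g(z)=(z',g(z)).
\]
This map is immersive at $z$ if and only if $Dg(z)\in\Mon$.

Fix $\sigma$ as in Proposition \ref{prop:sigma}. For each $p\in\cP$ choose a
linear form $\tau_p$ on $Z$ that vanishes on $\varphi(V)$ and has $\tau_p(p)=1$.
Choose also smooth functions $\chi_p$ on $Z\setminus\{0\}$, homogeneous of degree
zero and with disjoint supports, such that $\chi_p=1$ on an open cone $U_p\ni p$
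and $\tau_p(z)\geq|z|/2$ on the support of $\chi_p$. For a smooth function
$\theta:(0,\infty)\to(0,\infty)$, set
\[
h_\theta(z)=\sum_{p\in\cP}\sigma(p)\,\chi_p(z)\,\theta(\tau_p(z))\,A\pi z
\qquad(z\neq0).
\]

\begin{lemma}\label{lemma:theta}
There is $\varepsilon_0>0$ such that $D(g_0+h_\theta)$ maps $Z\setminus\{0\}$ to
$\Mon$ whenever $\theta(t)\leq\varepsilon_0t$ for all $t$. For
$\theta_0(t)=\varepsilon_0t$, the restriction of $D(g_0+h_{\theta_0})$ to $S$ is
null-homotopic in $\Mon$.
\end{lemma}

\begin{proof}
Since $D\tau_p=0$, no derivative of $\theta$ occurs in $Dh_\theta$. Hence
$|Dh_\theta(z)|\leq C\varepsilon_0|z|$, with $C$ independent of $\theta$, and
\begin{equation}\label{eq:Dh}
Dh_\theta(z)=\sigma(p)\,\theta(\tau_p(z))\,A\qquad(z\in U_p).
\end{equation}
Suppose $(M_0(z)+Dh_\theta(z))u=0$ with $z,u\neq0$. Divide by $|z|$ and apply
Lemma \ref{lemma:base}(iii) with $O_p\subset U_p\times\PP(V)$. If $\varepsilon_0$
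is small, we get $z\in U_p$ for some $p$ and, by \eqref{eq:lambda},
$\theta(\tau_p(z))=0$. This is impossible.

By \eqref{eq:Dh}, the map $Dh_{\theta_0}|_S$ has type $\sigma$. By the first part,
$M_0+tDh_{\theta_0}$ maps $S$ to $\Mon$ for all $0<t\leq1$. So its class at $t=1$
is $o(\sigma)=0$.
\end{proof}

\begin{definition}\label{def:f}
We set $f=f_g$ with $g=g_0+h$, where $h$ is chosen in one of two ways.
\begin{itemize}
\item[(a)] For any $n\geq10$, take $h=h_\theta$ with
$\theta(t)=\varepsilon_0te^{-1/t}$, and $h(0)=0$. This map is smooth and vanishes
to infinite order at the origin.
\item[(b)] For $n\equiv2\pmod4$, choose a linear form $\psi$ that vanishes on
$\varphi(V)$ and has no zero in $\cP$. Take $\sigma=\sign\psi$ and
$h(z)=t\psi(z)A\pi z$, with $t>0$ sufficiently small. Then $f$ is a polynomial map
of degree two and $Dh=t\psi A$. In this case $U_p$ denotes an open cone around $p$
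on which $\sigma(p)\psi>0$.
\end{itemize}
\end{definition}

In both cases $f$ is immersive outside the origin. In case (a) this is Lemma
\ref{lemma:theta}. In case (b) it follows from homogeneity, because $\psi A$ has
type $\sigma$. Moreover, in case (b) the class of $Dg|_S$ is $o(\sigma)=0$.

\section{The map $f$ is a $C^1$-limit of immersions}\label{sec:C1}

\begin{theorem}\label{th:C1}
There are smooth immersions $f_k:Z\to\R^{2n-1}$ such that the supports of $f_k-f$
shrink to the origin and the second derivatives of $f_k-f$ are uniformly bounded.
In particular, $f_k-f\to0$ in $C^{1,\alpha}$ for every $\alpha<1$.
\end{theorem}

\begin{proof}
Let $g_*=g_0+h_{\theta_0}$ in case (a) and $g_*=g$ in case (b). This map is
positively homogeneous of degree two and satisfies the hypotheses of Theorem
\ref{th:h}. Let $\hat g$ be the map given by that theorem, and put
$\hat g_r(z)=r^2\hat g(z/r)$. Then $\hat g_r=g_*$ for $|z|\geq r$, the map
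$D\hat g_r$ takes values in $\Mon$, and the second derivatives of $\hat g_r$ are
bounded independently of $r$. In case (b) we take $g_k=\hat g_{1/k}$.

In case (a), let $\beta:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,1/2]$ and
to $0$ on $[1,\infty)$. For $k\geq 1$ put
\[
\theta_k(t)=\beta(kt)\,\theta_0(t)+(1-\beta(kt))\,\theta(t).
\]
Then $0<\theta_k(t)\leq\varepsilon_0t$, so Lemma \ref{lemma:theta} applies to
$g_0+h_{\theta_k}$. This map equals $g$ for $|z|\geq2/k$ and equals $g_*$ on a
punctured ball $0<|z|<2r_k$, for some $0<r_k<1/k$. Moreover
$|\theta_k^{(j)}(t)|\leq Ct^{1-j}$ for $j=0,1,2$, with $C$ independent of $k$.
Hence its second derivatives are uniformly bounded on $Z\setminus\{0\}$. Let $g_k$
be obtained by replacing it with $\hat g_{r_k}$ on the ball $|z|<2r_k$.

In both cases the immersions $f_k=f_{g_k}$ are as required. If $f_k-f$ is
supported in a ball of radius $\rho\leq 1$, the bound on the second derivatives
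shows that its $C^{1,\alpha}$ norm is $O(\rho^{1-\alpha})$.
\end{proof}

\section{The map $f$ is not a $C^2$-limit of immersions}\label{sec:C2}

The main step concerns matrix-valued functions, which need not be derivatives.

\begin{proposition}\label{prop:persist}
Let $\sigma$ satisfy \eqref{eq:detect}, and let $U_p\ni p$ be open cones. There is
$\varepsilon>0$ with the following property. Let $B\subset Z$ be a closed ball
centered at $0$, and let $E:B\to H$ be a $C^1$ map with $E(0)=0$ and
$|dE|\leq\varepsilon/2$. Assume that $E(z)$ is a positive multiple of $\sigma(p)A$
for all $p\in\cP$ and $z\in U_p\cap B$. Then $M_0+E$ is not a $C^1$-limit of maps
$B\to\Mon$.
\end{proposition}

\begin{proof}
\emph{Choice of the constants.} Let $\Pi:H\to Z$ be a linear left inverse of
$M_0$. By \eqref{eq:detect}, there is $\kappa>0$ such that every $L\in\ker\Pi$
satisfies $|\omega_p(L)|\geq\kappa|L|$ for some $p$ at which $\sigma$ is odd.
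Replacing $p$ by $-p$ if necessary, we obtain
\begin{equation}\label{eq:wrong}
\sigma(p)\,\omega_p(L)\leq-\kappa|L|.
\end{equation}

For $p\in\cP$, define a linear map $Q_p:\R^I\to p^\perp\times v_p^\perp$ by
$Q_pT_p=\mathrm{id}$ and $Q_p(Av_p)=0$. This is possible by Lemma
\ref{lemma:base}(ii) and \eqref{eq:lambda}, and $\ker Q_p=\R Av_p$. Write
$\zeta=(\xi,\eta)\in p^\perp\times v_p^\perp$ and $u=v_p+\eta$. Choose
$0<\delta\leq1$ so small that, for all $p$ and all $|\zeta|\leq\delta$:
\begin{itemize}
\item $p+\xi\in U_p$, the form $\lambda_{p,u}$ is defined, and
$\lambda_{p,u}(Av_p)\neq0$;
\item $|\lambda_{p,u}(Lu)-\omega_p(L)|\leq\kappa|L|/2$ for all $L\in H$;
\item $|Q_p(M_0(\xi)\eta)|\leq\delta/3$.
\end{itemize}
The last condition can be met because its left-hand side is $O(\delta^2)$. Let
$C>0$ be such that $|Q_p(Ru)|\leq C|R|$ and $|\lambda_{p,u}(Ru)|\leq C|R|$ for all
these $p,u$ and all $R\in H$. Put $K=3C/\delta$, and choose $\varepsilon>0$ with
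\[
2C\varepsilon<\delta/3,\qquad 2CK\varepsilon<\kappa/2,\qquad
\varepsilon|\Pi|\leq1/2.
\]

\emph{Centering.} Let $4\rho$ be the radius of $B$, and suppose that maps
$M_k:B\to\Mon$, $k\geq1$, converge to $M_0+E$ in $C^1$. For large $k$, the map
$M_k-M_0$ is $\varepsilon$-Lipschitz. So $z\mapsto z-\Pi M_k(z)$ is
$\frac12$-Lipschitz, and its value at $0$ tends to $0$. It therefore has a fixed
point $z_k$, and $z_k\to0$.

Put $L_k=M_k(z_k)$. Then $L_k\in\ker\Pi$ and $L_k\to0$. Also $L_k\neq0$, because
$L_k\in\Mon$. After passing to a subsequence, \eqref{eq:wrong} holds for all $L_k$
with the same point $p$.

\emph{A zero near the half-line through $p$.} For large $k$, consider the cylinder
\[
\Gamma=\{(\zeta,r):\ |\zeta|\leq\delta,\ K|L_k|\leq r\leq\rho\}.
\]
On $\Gamma$ put $z=z_k+r(p+\xi)\in B$ and $u=v_p+\eta$, and define a continuous
map $\Theta=(\Theta_1,\Theta_2)$ by
\[
\Theta_1=r^{-1}Q_p\bigl(M_k(z)u\bigr),\qquad
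\Theta_2=\sigma(p)\,\lambda_{p,u}\bigl(M_k(z)u\bigr).
\]
The Lipschitz bound gives
\begin{equation}\label{eq:expansion}
M_k(z)=L_k+rM_0(p+\xi)+R,\qquad |R|\leq2\varepsilon r.
\end{equation}
Since $M_0(p+\xi)u=T_p\zeta+M_0(\xi)\eta$, we have on all of $\Gamma$
\[
|\Theta_1-\zeta|\leq\delta/3+C/K+2C\varepsilon<\delta.
\]
On the face $r=K|L_k|$, formulas \eqref{eq:lambda}, \eqref{eq:wrong} and
\eqref{eq:expansion} give
\[
\Theta_2=\sigma(p)\,\lambda_{p,u}(L_ku+Ru)
\leq(-\kappa/2+2CK\varepsilon)\,|L_k|<0.
\]
On the face $r=\rho$, the function $\Theta_2$ converges uniformly, as
$k\to\infty$, to $\sigma(p)\lambda_{p,u}\bigl(E(\rho(p+\xi))u\bigr)$. This limit
is continuous and positive, so $\Theta_2>0$ on that face for large $k$.

Let $r_*$ be the midpoint of $[K|L_k|,\rho]$. By these three estimates, the linear
homotopy from $\Theta$ to $(\zeta,r)\mapsto(\zeta,r-r_*)$ has no zero on
$\partial\Gamma$. Hence $\Theta$ has Brouwer degree one and vanishes at some point
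of $\Gamma$. At that point $M_k(z)u$ is a multiple of $Av_p$ and is annihilated by
$\lambda_{p,u}$. So $M_k(z)u=0$ with $u\neq0$, a contradiction.
\end{proof}

\begin{theorem}\label{th:C2}
The map $f$ of Definition \ref{def:f} is not a $C^2$-limit of immersions on any
neighborhood of the origin.
\end{theorem}

\begin{proof}
Suppose that immersions $F_k=(F_k',F_k'')$, with values in $Z'\times\R^I$,
converge to $f$ in $C^2$ near $0$. The maps $\Psi_k(z)=F_k'(z)+\varphi(\pi z)$
converge to the identity in $C^2$. For large $k$ their inverses are defined on a
fixed small ball $B$, where they also converge to the identity in $C^2$. On $B$ we
have $F_k\circ\Psi_k^{-1}=f_{g_k}$, with $g_k=F''_k\circ\Psi_k^{-1}\to g$ in $C^2$.
Thus the maps $Dg_k:B\to\Mon$ converge to $M_0+Dh$ in $C^1$.

The map $E=Dh$ vanishes at $0$ and is a positive multiple of $\sigma(p)A$ on
$U_p$. Let $\varepsilon$ be as in Proposition \ref{prop:persist}. In case (a) we
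have $|dE|\leq\varepsilon/2$ after shrinking $B$. In case (b) the same bound holds
once $t$ is small, since $\varepsilon$ does not depend on $t$. This contradicts
Proposition \ref{prop:persist}.
\end{proof}

\begin{corollary}\label{cor:range}
Let $q\geq19$ and $d\leq q$. There is a smooth map $[-1,1]^d\to\R^q$ which is a
$C^1$-limit but not a $C^2$-limit of immersions if and only if $q\leq2d-1$.
\end{corollary}

\begin{proof}
For $q\geq2d$ there is no such map, by Whitney's density theorem. Assume
$q\leq2d-1$. We first find an example $F$ on a cube of dimension
$d_0=\lfloor q/2\rfloor+1\leq d$.

If $q=2n-1$, take $F=f$. If $q=2n$, take $F(z,s)=(f(z),s)$, which is a $C^1$-limit
of immersions by Theorem \ref{th:C1}. Suppose that immersions $G_k$ converge to
this map in $C^2$. Near the origin, the zero set of the last component of $G_k$ is
a graph $s=s_k(z)$, with $s_k\to0$ in $C^2$. The maps $G_k(z,s_k(z))$ are then
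immersions in $\R^{2n-1}\times\{0\}$ that converge to $f$ in $C^2$, contrary to
Theorem \ref{th:C2}.

Now put $\widetilde F(y,w)=F(y)$ for $y\in[-1,1]^{d_0}$ and
$w\in[-1,1]^{d-d_0}$. Restriction to $w=0$ shows that $\widetilde F$ is not a
$C^2$-limit of immersions. On the other hand, let $F_k$ be immersions converging
to $F$ in $C^1$. The normal bundle of $F_k$ is trivial and has rank
$q-d_0\geq d-d_0$. So there are pointwise independent smooth normal fields
$\nu_{k,1},\dots,\nu_{k,d-d_0}$. If $t_k>0$ tends to zero fast enough, the maps
\[
(y,w)\longmapsto F_k(y)+t_k\sum_j w_j\,\nu_{k,j}(y)
\]
are immersions and converge to $\widetilde F$ in $C^1$.
\end{proof}

\begin{remark}
For $n=10$ the construction uses two sets of six general lines, and case (b) gives
a quadratic map $\R^{10}\to\R^{19}$. By Theorems \ref{th:C1} and \ref{th:C2}, its
singular point can be removed inside an arbitrarily small ball with a bounded
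change of the second derivatives, but this change cannot be made arbitrarily
small.
\end{remark}

\end{document}
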